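\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\TT{\mathbb T}
\newcommand\nn{\mathbf n}
\newcommand\fe{\mathfrak e}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cY{\mathcal Y}
\newcommand\II{\mathrm{II}}

\begin{document}

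\title{Small periodic solutions of the membrane equation\\ in two space dimensions can blow up in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the plane, small solutions of quasilinear wave equations with null nonlinearities are global by a theorem of Alinhac, and Dong, LeFloch and Lei showed that their top-order energy stays bounded. One may ask whether the null structure still prevents a cascade of energy to high frequencies when waves do not decay. We answer this question on the square torus for the membrane (Born--Infeld) equation, which satisfies the null condition to all orders and conserves a positive energy. We construct smooth data, arbitrarily small in any given Sobolev space, whose solution first develops an arbitrarily large $H^2$ norm and then blows up in finite time. The construction also gives finite-time blowup for small periodic irrotational flows of the Chaplygin gas.
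\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.}
Alinhac \cite{Alinhac} proved that the null conditions give global existence for quasilinear wave equations in $\RR^{1+2}$ with small, compactly supported data. His bound for the top-order energy grows with time. This left open whether energy really moves to high frequencies, even when the basic energy is conserved. Dong, LeFloch and Lei \cite{DLL} showed that it does not; see also Li \cite{Li}. These proofs combine the null structure with the decay of waves in the plane.

We study the same question on the torus, where there is no decay. We consider the membrane equation
\begin{equation}\label{eq:main}
\del_\alpha\bigg(\frac{\del^\alpha u}{\sqrt{1+\del^\beta u\,\del_\beta u}}\bigg)=0,
\qquad (u,\del_0u)|_{x^0=0}=(u_0,u_1),
\end{equation}
where $x^0$ is the time, $(x^1,x^2)\in\TT^2=(\RR/2\pi\ZZ)^2$, and indices are raised with $\mathrm{diag}(-1,1,1)$. It says that the graph $x^3=u$ is a timelike minimal hypersurface in $\RR^{1+3}$. This equation is a very favorable case for stability. It has a positive conserved energy, it satisfies the null condition to all orders around every timelike plane, and its small solutions in the plane are global \cite{Lindblad}.

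\paragraph{Other models.}
The cascade problem on compact domains was put forward by Bourgain \cite{Bourgain}. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found small solutions of the cubic Schr\"odinger equation on $\TT^2$ whose Sobolev norms become arbitrarily large. Quasilinear results of this kind are recent. Maspero and Murgante \cite{MM} treated a fractional Schr\"odinger equation, Langella, Maspero, Murgante and Terracina \cite{LMMT} water waves with constant vorticity, and Cacchi\`o, Giuliani, Iandoli and Scandone \cite{CGIS} Schr\"odinger equations on $\TT^2$. Kehle and Moschidis \cite{KM} treated a cubic wave equation without null structure on Schwarzschild--AdS spacetimes and on perturbed hemispheres. These works prove inflation of high norms and do not decide whether the solutions are global.

\paragraph{Main result.}
By a solution of \eqref{eq:main} we mean a smooth one with $1+\del^\beta u\,\del_\beta u>0$. We write $T_*$ for its lifespan.

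\begin{theorem}\label{thm:main}
For every integer $k\ge1$ and every $\eps>0$ there are $u_0,u_1\in C^\infty(\TT^2)$ with
$$
\|u_0\|_{H^{k+1}}+\|u_1\|_{H^k}\le\eps
$$
for which the solution of \eqref{eq:main} \textbf{blows up in finite time}: $T_*<\infty$. Moreover, there is a time $T'\in[T_*-2,T_*)$ such that
\begin{equation}\label{eq:cascade}
\sup_{0\le x^0\le T'}\|\del u\|_{L^\infty}\le\eps,
\qquad \|\del u(T')\|_{H^1}\ge 1/\eps .
\end{equation}
\end{theorem}

Adding dummy variables gives the same conclusion on $\TT^d$ for all $d\ge2$. It is false for $d=1$, where the explicit solution formula \cite{BC} shows that small solutions are global.

The obstruction to continuation is an infinite gradient. We follow the minimal hypersurface generated by the data up to a point where its tangent plane is vertical. We do not claim that this is the earliest singular point of $u$, or that the hypersurface becomes singular as a parametrized surface. In fluid variables the corresponding obstruction is an infinite density, and we obtain the following.

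\begin{corollary}\label{cor}
For every $k\ge1$ and $\eps>0$ there are smooth data on $\TT^2$ with $\operatorname{curl}v_0=0$ and $\|(\rho_0-1,v_0)\|_{H^k}\le\eps$ for which the Euler equations of the Chaplygin gas,
$$
\del_t\rho+\operatorname{div}(\rho v)=0,\qquad \del_tv+v\cdot\nabla v+\rho^{-1}\nabla(-1/\rho)=0,
$$
have no global smooth solution with $\rho>0$.
\end{corollary}

\paragraph{Brief history on related topics.}
Small periodic solutions of genuinely nonlinear equations form shocks, as Lax \cite{Lax} showed; see Klainerman and Majda \cite{KlMa} for degenerate cases. That mechanism needs the speed of a plane wave to depend on its own amplitude. It is absent from \eqref{eq:main}, which is totally linearly degenerate. On the whole space, plane waves of \eqref{eq:main} with compactly supported profile are stable under localized perturbations in dimension at least three \cite{AW}. For other null equations, see the stability and instability results of Anderson and Zbarsky \cite{AZ}.

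Several ideas in our proof have earlier sources. A periodic characteristic which attracts its neighbors compresses waves at an exponential rate; this is the cumulative Doppler effect in vibrating cavities \cite{LP}. In \cite{MM,LMMT}, a few low modes of a nonlinear solution create such an attractor for its high modes. We compare the growth of an approximate solution with a nearly sharp linear growth bound, in the manner of Grenier \cite{Grenier}. We control good derivatives by Alinhac's ghost weight \cite{Alinhac}.

\paragraph{Main challenge.}
A small background can compress a pulse only slowly, and it amplifies errors as fast as it amplifies the pulse. If we simply waited for the slope of the pulse to reach size one, we would have to control its strong self-interaction for a very long time.

Focusing offers a way around this. In two dimensions, a pulse of wavelength $\lambda$ and slope $\lambda^{1/2}$ is still almost linear, yet its slope reaches size one if it converges to a point. However, compression drives all nearby wave fronts onto a single null hypersurface, so the focusing cannot be encoded in the data of the pulse. The background must act as a lens which is switched on late and whose aberrations vanish to high order. It must also solve the equation.

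\paragraph{Strategy of the proof.}
We perturb the small exact solution $u=\frac2p\cos(x^0+x^1)$ by resonant waves of much smaller amplitude $b$. At first order in $b$ they create a null hypersurface which attracts nearby rays at the rate $b$. At second order we add an unstable mode, which switches on the lens, and finitely many stationary modes, which remove its aberrations. A tiny pulse then travels for a time of order $b^{-1}\log(1/b)$, while its wavelength drops from $b^K$ to $b^N$ with $N\gg K$, and finally focuses.

We write the true solution as a normal graph over the background. The error of the linear approximation is driven by a source which grows like $e^{3bt/2}$, and our energy estimates allow no faster growth. Very near the focus, a Lorentz boost turns the pulse into a small wave. This lets us follow it until its slope in the original frame is large.

\paragraph{Outline of this paper.}
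Section \ref{sec:frame} sets up the geometry. Section \ref{sec:back} constructs the background, and Section \ref{sec:energy} proves linear estimates on it. Section \ref{sec:pulse} constructs the pulse. Section \ref{sec:proof} contains the nonlinear estimates and the proofs of the main results.

\section{Geometric framework}\label{sec:frame}

\subsection{Notation}
We choose parameters in the following order. The odd integer $p$ is large in terms of $k$ and $\eps$, and $\nu=p^2+2$. The number $\eta>0$ is small and is fixed in Section \ref{sec:energy}. The integer $K$ is a large absolute constant, and $N=K(k+10)$. Finally $b\to0^+$.

Implicit constants may depend on everything except $b$. The letter $B$ denotes a quantity $b^{-C}$ with an \emph{absolute} exponent $C$, which may change from line to line but does not depend on $K$ or $N$. We write $O(b^{a-})$ for $O(b^a|\log b|^C)$ with some $C$ independent of $b$. Such bounds on the background and its coefficients are understood to hold for derivatives of every order.

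\subsection{Coordinates adapted to a plane wave}
Put $\bar s=x^0+x^1$, $\bar q=p^2(x^0-x^1)$, $y=2px^2$ and $\bar z=2px^3$. We use the metric $-4d\bar s\,d\bar q+dy^2+d\bar z^2$, which is $4p^2$ times the Minkowski metric. With a constant $\varkappa$ to be chosen, define coordinates $(s,q,y,z)$ by
\begin{equation}\label{eq:coord}
\bar s=s+\varkappa b^2t,\qquad \bar q=q+2s-\sin2s-2z\sin s,\qquad \bar z=4\cos s+z,
\qquad t:=s+q/\nu .
\end{equation}
The metric becomes
$$
-4ds\,dq+8z\cos s\,ds^2+dy^2+dz^2-4\varkappa b^2\,dt\,d\bar q .
$$
It is invariant under each of
\begin{equation}\label{eq:sym}
y\mapsto-y,\qquad (s,q)\mapsto(-s,-q),\qquad (s,z)\mapsto(s+\pi,-z).
\end{equation}
For $b=0$ the surface $z=0$ is the plane wave $u=\frac2p\cos(x^0+x^1)$.

Let $\cM$ be the quotient of $\RR^3_{s,q,y}$ by the translations $(2\pi,-2\pi\nu,0)$ and $(0,0,2\pi)$. These correspond to $x^1\mapsto x^1+2\pi$ and $x^2\mapsto x^2+\pi/p$. We use $t$ as the time function on $\cM$. Its level sets are tori, on which all norms are taken unless we say otherwise.

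For $b=0$ the area density of a graph $z=\phi$ is a constant multiple of $(1-\phi_s\phi_q+\phi_y^2-2\phi\phi_q^2\cos s)^{1/2}$. On $z=0$, the only nonzero component of the second fundamental form is $\II_{ss}=-4\cos s+O(b^2)$, and $g^{ss}=\varkappa b^2/\nu+O(b^4)$. Hence the mean curvature of $z=\phi$ has the Taylor expansion
\begin{equation}\label{eq:H}
H[\phi]=\Box\phi-(2\phi\phi_{qq}+\phi_q^2)\cos s-\frac{4\varkappa}{\nu}b^2\cos s+\cdots,
\qquad \Box:=-\del_s\del_q+\del_y^2 .
\end{equation}
The omitted terms have total degree at least three in $b$, $\phi$ and the derivatives of $\phi$. They contain only even powers of $b$, and their coefficients are trigonometric polynomials in $s$.

\subsection{Normal graphs}
Let $X$ parametrize a timelike hypersurface with metric $g$, unit normal $\nn$, second fundamental form $\II$ and mean curvature $H_0$. For a small function $\phi$ put
$$
(g_\phi)_{\alpha\beta}=(X_\alpha+\phi\nn_\alpha)\cdot(X_\beta+\phi\nn_\beta),
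\qquad \sigma=g_\phi^{\alpha\beta}\phi_\alpha\phi_\beta .
$$
The hypersurface $X+\phi\nn$ has metric $\tilde g=g_\phi+d\phi^2$. It is timelike if $1+\sigma>0$, and it has the normal
\begin{equation}\label{eq:normal}
\mathbf N=\nn-g_\phi^{\alpha\beta}\phi_\alpha(X_\beta+\phi\nn_\beta).
\end{equation}
It is minimal if and only if
\begin{equation}\label{eq:P}
\cP(\phi):=\tilde g^{\alpha\beta}\del_\alpha\del_\beta(X+\phi\nn)\cdot\mathbf N
=\tilde g^{\alpha\beta}\del_\alpha\del_\beta\phi+F(x,\phi,\del\phi)=0 .
\end{equation}
Here $F$ is a polynomial in $\del\phi$ and $(1+\sigma)^{-1}$ with coefficients smooth in $(x,\phi)$.

When $\del\phi$ is also small, we write $\cP(\phi)=H_0+L\phi+\cN(\phi)$, where $L=\Box_g+|\II|_g^2$ is the Jacobi operator and
\begin{equation}\label{eq:N}
\cN(\phi)=\gamma^{\alpha\beta}\del_\alpha\del_\beta\phi+F_2,
\qquad
\gamma^{\alpha\beta}=\phi\,a^{\alpha\beta}-\frac{\del^\alpha\phi\,\del^\beta\phi}{1+\del^\mu\phi\,\del_\mu\phi}.
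\end{equation}
Indices are now raised with $g$. The functions $a^{\alpha\beta}$ and $F_2$ are smooth in $(x,\phi,\del\phi)$, and $F_2$ vanishes to second order in $(\phi,\del\phi)$. The advantage of this gauge is that no quadratic term $\del\phi\,\del^2\phi$ occurs.

\section{Construction of the background}\label{sec:back}

\subsection{Resonant interactions}
Set
$$
\varphi=\cos(s+q)\cos y+\eta\cos(3s+12q)\cos6y,\qquad h=2\varphi\cos s,\qquad
\cB v=\del_q(hv_q)+h_{qq}v .
$$
Then $\Box\varphi=0$, and the linearization of \eqref{eq:H} at $b\varphi$ is $\Box-b\cB+O(b^2)$.

A \emph{mode} is a frequency $\zeta=(j,n,l)\neq0$ for which $e^{i(js+nq+ly)}$ is a free wave on $\cM$. This means
$$
jn=l^2,\qquad j-\nu n\in\ZZ,\qquad l\in\ZZ .
$$
We join two modes by an edge if their difference is one of the frequencies of $h$:
\begin{equation}\label{eq:freq}
\pm(0,1,\pm1),\qquad\pm(2,1,\pm1),\qquad\pm(2,12,\pm6),\qquad\pm(4,12,\pm6).
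\end{equation}

\begin{lemma}\label{lem:graph}
\begin{enumerate}
\item[(i)] All connected components of this graph are finite.
\item[(ii)] An edge of type $\pm(2,1,\pm1)$ joins one of $\pm(1,0,0)$ to one of $\pm(1,1,\pm1)$. So does an edge of type $\pm(0,1,\pm1)$ between integer modes.
\item[(iii)] The modes $\pm(1,l^2,l)$ are isolated, except for those in the component
$$
\mathcal C_0=\{\pm(1,0,0),\ \pm(1,1,\pm1),\ \pm(3,12,\pm6)\},
$$
in the components $\mathcal C_1=\{(1,9,3),-(3,3,3)\}$ and $\mathcal C_2=\{(1,36,6),(3,48,12)\}$, and in the images of $\mathcal C_1,\mathcal C_2$ under the reflections $\zeta\mapsto-\zeta$ and $l\mapsto-l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) No frequency $\omega$ in \eqref{eq:freq} lies on the cone $jn=l^2$. So if $\zeta$ and $\zeta+\omega$ both lie on the cone, then $\zeta$ belongs to an affine plane which misses the origin. Different $\omega$ give different planes, and a line which misses the origin meets the cone at most twice. Thus only finitely many modes have more than one neighbor, and (i) follows.

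(ii) For $\omega=(2,1,\pm1)$ the plane is $j+2n+1=\pm2l$. Hence $(\nu+2)n\in\ZZ$ and $j$ is rational. Since $j^2-(j-\nu n)j-\nu l^2=0$, it is an integer. Then $2n$ and $\nu n$ are integers, and so is $n$ because $\nu$ is odd. Eliminating $l$ gives $(j+1)^2+(2n+1)^2=1$, so $\zeta=(-1,0,0)$ or $(-1,-1,\mp1)$.

For $\omega=(0,1,\pm1)$ the plane is $j=1\pm2l$. If $n$ is an integer, then $j$ divides $l^2$ and is prime to $l$. So $|j|=1$, and $\zeta=(1,0,0)$ or $(-1,-1,\mp1)$.

(iii) Take $\zeta=(1,l^2,l)$ and let $\omega$ be, in turn, $(2,12,\pm6)$, $(-2,-12,\pm6)$, $(4,12,\pm6)$, $(-4,-12,\pm6)$. The condition that $\zeta+\omega$ be a mode reads
$$
l^2=\pm6l,\qquad l^2\pm6l+12=0,\qquad l^2\mp3l+6=0,\qquad l^2=\mp3l .
$$
The middle two equations have no real root. Together with (ii), the other two give the listed edges. The listed modes with $|j|=3$ have no further neighbors, because none of $5n$, $7n$ with $n\in\{15,24,60\}$ is a square.
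\end{proof}

Let $\Pi$ be the projection of finite sums of exponentials onto the modes. Put
$$
D=-(\del_q+\nu^{-1}\del_s),\qquad \cA=D^{-1}\Pi\cB\Pi .
$$
On a mode, $D$ is multiplication by $-i(n+j/\nu)\ne0$, and the sign of $n+j/\nu$ tells on which half of the cone the mode lies. The matrix of $\Pi\cB\Pi$ is real and symmetric. Its entry on an edge is $-\hat h(\zeta'-\zeta)(n^2-nn'+n'^2)\neq0$, and its other entries vanish. It follows that $\cA$ is invertible on $\mathcal C_1$ and $\mathcal C_2$. On $\mathcal C_1$, whose modes lie on opposite halves of the cone, its eigenvalues are $\pm\mu$ with $\mu>0$.

On $\mathcal C_0$, writing a bar for the mean in $(q,y)$, we compute
\begin{equation}\label{eq:C0}
\Pi\cB\sin s=0,\qquad \Pi\cB\cos s=\varphi_{qq},\qquad
\Pi\cB v=-2\,\overline{\varphi_qv_q}\,\cos s\quad\text{if }\bar v=0 .
\end{equation}
So $\cA$ maps the span of $\mathcal C_0$ into
$$
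\mathcal S=\operatorname{span}\{\sin s,\ \sin(s+q)\cos y,\ \sin(3s+12q)\cos6y\},
$$
and $\cA$ vanishes on $\mathcal S$.

\begin{lemma}\label{lem:spec}
On any given finite union of components, $\|e^{\tau\cA}\|\lesssim e^{|\tau|}$ for all $\tau\in\RR$, provided $\eta$ is small enough.
\end{lemma}

\begin{proof}
By continuity it suffices to show that the spectrum is imaginary when $\eta=0$. Only the first two types of edges are then active. An edge between opposite halves of the cone has a frequency with $jn\ge l^2$, so it is of type $\pm(2,1,\pm1)$ and lies in $\mathcal C_0$. There $\cA^2=0$. On the other components $\cA$ is skew-adjoint for the inner product with weights $|n+j/\nu|$.
\end{proof}

\subsection{An approximate solution of high order}
Fix
$$
T=(N-K)b^{-1}\log(1/b)+O(1)\qquad\text{with}\qquad \sin\big(T-\tfrac{\pi}{2\nu}\big)=1 .
$$
For a real parameter $c_1$ put $\tau=bt$ and $\fe=\exp\big(\mu(\tau-bT+c_1)\big)$.

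\begin{proposition}\label{prop:back}
Let $\varkappa=\frac\nu4\overline{\varphi_q^2}$, and let $c_1,d_7,\dots,d_{N+7}$ range over a bounded set. On $0\le t\le T+3/b$ there is a function
$$
\phi_b=b\varphi+b^2\phi_2+O(b^{3-}),\qquad H[\phi_b]=O(b^{4N}),
$$
which is even in $y$ and depends smoothly on the parameters. Here $\phi_2$ is a trigonometric polynomial in $(s,q,y)$ whose coefficients are polynomials in $\tau$ and $\fe$. At $q=\pi/2$, and with $\tau$ frozen, the mean in $s$ of $2\phi_2\cos s$ is
\begin{equation}\label{eq:lens}
U_0(y)+\sum_{l=7}^{N+7}d_l\cos ly+\fe\cos3y ,
\end{equation}
where $U_0$ is independent of $b$, $\tau$ and the parameters.
\end{proposition}

\begin{proof}
We insert $\sum_ib^i\phi_i(\tau,s,q,y)$ with $\phi_1=\varphi$ into \eqref{eq:H}, treating $\tau$ as an independent variable. Each $\phi_i$ will be a real trigonometric polynomial with integer frequencies, even in $y$, with coefficients polynomial in $\tau$ and $\fe$. By the last symmetry in \eqref{eq:sym} we may require that only odd $j$ occur. The zero frequency is then absent, so $\Box$ is invertible on the range of $1-\Pi$.

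At order $b^2$ the equation is $\Box\phi_2=\frac12\cB\varphi+\frac{4\varkappa}\nu\cos s$. By \eqref{eq:C0} and the choice of $\varkappa$, the right side is annihilated by $\Pi$. This determines $(1-\Pi)\phi_2$, which is independent of $\tau$. At order $b^{i+1}$ with $i\ge2$ the equation is
$$
\Box\phi_{i+1}+(D\del_\tau-\cB)\phi_i=G_i ,
$$
where $G_i$ is determined by $\phi_1,\dots,\phi_{i-1}$. Applying $\Pi$ gives
\begin{equation}\label{eq:solv}
(\del_\tau-\cA)\Pi\phi_i=f_i:=D^{-1}\Pi\big(G_i+\cB(1-\Pi)\phi_i\big).
\end{equation}
By Lemma \ref{lem:graph}(i) this is a finite system with constant coefficients. It therefore has a solution which is polynomial in $\tau$ and $\fe$ and depends linearly on $f_i$. The rest of the equation determines $(1-\Pi)\phi_{i+1}$. We stop at $i=4N+1$. Since $\tau\lesssim|\log b|$ and $\fe\lesssim1$, the stated bounds follow.

It remains to choose $\Pi\phi_2$ so that \eqref{eq:lens} holds. Only the modes with $j=\pm1$ matter for this. The function $f_2$ is independent of $\tau$, and it is odd under $(s,q)\mapsto(-s,-q)$ by \eqref{eq:sym}.
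\begin{itemize}
\item On $\mathcal C_0$ we have $f_2\in\mathcal S$, so $c_0\cos s+\tau(f_2+c_0\cA\cos s)$ solves \eqref{eq:solv}. By \eqref{eq:C0} we can choose $c_0$ so that $\tau\sin(s+q)\cos y$ does not appear. The other two terms containing $\tau$ have mean zero in $s$ after multiplication by $\cos s$.
\item On $\mathcal C_1$, $\mathcal C_2$ and their reflections we take the stationary solution $-\cA^{-1}f_2$.
\item On the isolated modes $\pm(1,l^2,l)$ we have $f_2=0$, and we take the zero solution. Indeed, each frequency $(n,l)$ of $f_2$ is a sum of one or three of the vectors $(\pm1,\pm1)$, $(\pm12,\pm6)$. The only squares among such $n$ are $1$, $25$ and $36$, and $n=25$ forces $|l|\in\{1,11,13\}$.
\end{itemize}
Finally we add two homogeneous solutions of \eqref{eq:solv}. The first is $\sum_l d_l\cos\big(s+l^2(q-\frac\pi2)\big)\cos ly$. The second is $\fe$ times the eigenfunction with eigenvalue $\mu$ of the form
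$$
\Big(\cos\big(s+9(q-\tfrac\pi2)\big)+\operatorname{Re}\big(Ce^{3i(s+q)}\big)\Big)\cos3y. \qedhere
$$
\end{proof}

From now on $X,g,\nn,\II,H_0,L,\cP$ refer to the background $z=\phi_b$. The derivatives of $X$ of every positive order are bounded uniformly in $b$, and $H_0=O(b^{4N})$. We have
\begin{equation}\label{eq:g}
g=-4ds\,dq+dy^2+(4bh+8b^2\phi_2\cos s)\,ds^2+b^2g_2+O(b^{3-}),
\end{equation}
where the coefficients of $g_2$ are trigonometric polynomials independent of $\tau$ and the parameters. Also $\II_{ss}=-4\cos s+O(b)$, $\II_{qq}=b\varphi_{qq}+O(b^{2-})$, and the other components are $O(b)$. Therefore
\begin{equation}\label{eq:L}
\Box_g=\Box-b\,\del_q(h\,\del_q\,\cdot\,)+O(b^{2-}),\qquad |\II|_g^2=-bh_{qq}+O(b^{2-}),\qquad L=\Box-b\cB+O(b^{2-}).
\end{equation}

\section{Energy estimates on the background}\label{sec:energy}

The numerical constant in the next lemma matters later.

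\begin{lemma}\label{lem:energy}
Let $0\le i\le3$, let $\gamma^{\alpha\beta}$ be symmetric with $|\gamma|\le b$, and suppose that
$$
\big(\Box_g+\gamma^{\alpha\beta}\del_\alpha\del_\beta-i\,b\,h_q\del_q\big)v=f .
$$
There is an energy $E_i[v]\sim\|\del v\|_{L^2}^2$ such that
$$
\frac{d}{dt}E_i\le1.28\,(1+2i)\,b\,E_i
+C\Big(\|f\|_{L^2}+\sum_{\mu,\alpha}\|\del_\mu\gamma^{\alpha\beta}\,\del_\beta v\|_{L^2}\Big)E_i^{1/2}.
$$
The constants are uniform for small $\eta$. The same statement holds with the direction of time reversed.
\end{lemma}

\begin{proof}
We have $|h_q|\le2(1+12\eta)|\cos s|$, and the mean of $2|\cos s|$ is $4/\pi<1.275$. So for small $\eta$ there is a smooth $2\pi$-periodic function $m(s)\ge|h_q|$ with mean $1.275$. With a small constant $\epsilon_1>0$ put
$$
a(s)=1+(1+2i)b\int_0^s(1.275-m),\qquad Z=a\del_q+\epsilon_1\del_s,\qquad
\tilde g^{\alpha\beta}=g^{\alpha\beta}+\gamma^{\alpha\beta},
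$$
\begin{equation}\label{eq:current}
\cJ^\alpha=-2\tilde g^{\alpha\beta}v_\beta\,Zv+Z^\alpha\tilde g^{\beta\mu}v_\beta v_\mu .
\end{equation}
Let $E_i$ be the integral over a slice of
$$
e=\cJ^\alpha\del_\alpha t=v_q^2+\epsilon_1v_y^2+\nu^{-1}(v_y^2+\epsilon_1v_s^2)+O(b)|\del v|^2 .
$$
By \eqref{eq:L},
\begin{align*}
\del_\alpha\cJ^\alpha={}&\big(a'-(1+2i)bh_q\big)v_q^2+O(\epsilon_1b)\big(v_q^2+|v_qv_s|\big)+O(b^{2-})|\del v|^2\\
&+O\Big(|f|+\sum_{\mu,\alpha}|\del_\mu\gamma^{\alpha\beta}v_\beta|\Big)|\del v| .
\end{align*}
The first term is at most $1.275(1+2i)bv_q^2$. The second is at most $C\epsilon_1^{1/2}be$, with $C$ independent of $\epsilon_1$. We fix $\epsilon_1$ small and integrate. For the reversed direction we change the sign of $a-1$.
\end{proof}

Write $\|w\|_\delta=\|w\|_{H^\delta}+\|\del_tw\|_{H^{\delta-1}}$.

\begin{proposition}\label{prop:lin}
If $\eta$ is small enough, every solution of $Lw=0$ satisfies
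$$
\|w(t_1)\|_\delta\lesssim b^{-1}e^{\frac32b|t_1-t_0|}\|w(t_0)\|_\delta,
\qquad 0\le\delta\le1,\quad t_0,t_1\in[0,T].
$$
\end{proposition}

\begin{proof}
We first take $\delta=1$ and $t_1\ge t_0$; the other order is treated in the same way. Apply Lemma \ref{lem:energy} with $i=0$, $\gamma=0$ and $f=O(b)w$. Let $w_{\le R}$ be the part of $w$ with spatial frequencies at most $R$. For a large $R$, independent of $\eta$, we get
\begin{equation}\label{eq:high}
\frac d{dt}E_0^{1/2}\le bE_0^{1/2}+Cb\|w_{\le R}\|_{L^2}.
\end{equation}
We now fix $\eta$ so that Lemma \ref{lem:spec} holds on the components which contain a mode of spatial frequency at most $R$.

We estimate $w_{\le R}(t_1)$ through the symplectic pairing
$$
\Omega(w,\Psi)=\int g^{t\alpha}(\Psi\,\del_\alpha w-w\,\del_\alpha\Psi)\sqrt{|g|}\,dq\,dy,
\qquad\Big|\frac{d\Omega}{dt}\Big|\lesssim\|w\|_{L^2}\|L\Psi\|_{L^2}.
$$
If $v_1$ is a mode of spatial frequency at most $R$, we take
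$$
v=e^{b(t-t_1)\cA}v_1,\qquad\Psi=v+b\,\Box^{-1}(1-\Pi)\cB v ,
$$
where the operators act with $bt$ frozen. By \eqref{eq:L}, $L\Psi=O(b^{2-})e^{b|t-t_1|}$.

For the zero spatial frequency we use ambient symmetries. If $\xi$ is a Killing field of Minkowski space, then $L(\nn\cdot\xi)=-\xi^\top H_0$, where $\xi^\top$ is the tangential part of $\xi$. This is negligible. The translation in $x^3$ gives $\Psi=1+O(b)$. By \eqref{eq:coord}, on the background
\begin{equation}\label{eq:x0}
x^0=\frac{\nu t-\sin2s}{2p^2}+O(b^{1-}).
\end{equation}
So a suitably centered and normalized boost in the $(x^0,x^3)$-plane gives
$$
\Psi=(t-t_1)(1+O(b))+C\sin2s+O(b^{1-}).
$$
Note that $\sin2s$ is a combination of modes of low frequency.

Up to errors $O(b^{1-})$, the Cauchy data at $t_1$ of all these functions form a basis, with uniform bounds, of the data of frequency at most $R$. Hence
$$
\|w_{\le R}(t_1)\|_{L^2}\lesssim b^{-1}e^{b(t_1-t_0)}\|w(t_0)\|_1+b^{1/2}\|w(t_1)\|_1
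+b^{3/2}\int_{t_0}^{t_1}e^{b(t_1-t)}\|w(t)\|_1\,dt .
$$
Let $M=\sup_{t\ge t_0}e^{-\frac32b(t-t_0)}\|w(t)\|_1$. The last bound and \eqref{eq:high} give $M\lesssim b^{-1}\|w(t_0)\|_1+b^{1/2}M$, which proves the case $\delta=1$. The case $\delta=0$ follows by duality, since $\Omega$ is conserved on pairs of solutions. Interpolation gives the rest.
\end{proof}

We also use the local Strichartz estimate \cite{MSS,Tataru}. In two space dimensions, for metrics bounded in $C^\infty$ with uniformly spacelike slices, on a time interval $I$ of bounded length, and for $\delta>3/4$, it reads
\begin{equation}\label{eq:strich}
\|w\|_{L^4(I;L^\infty)}\lesssim\sup_I\|w\|_\delta+\|\Box_gw\|_{L^1(I;H^{\delta-1})}.
\end{equation}

\section{A focusing pulse}\label{sec:pulse}

In this section we use the coordinates $(t,q,y)$, and we put $r=\min(1,T-t)$.

\subsection{The wave front}
A surface $q=Q(t,y)$ with small slope is null if and only if $Q_t=\cH(t,Q,y,Q_y)$. Here $\cH(t,q,y,v)$ is the small root of the equation which says that $dq-\cH\,dt-v\,dy$ is null for $g$. For bounded $v$, \eqref{eq:g} gives
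$$
\cH(t,q,y,bv)=bh+b^2\big(-v^2+2\phi_2\cos s+h_2\big)+O(b^{3-}),
$$
where $h_2$ is a trigonometric polynomial independent of $\tau$ and the parameters. The mean of $h$ in $t$ is $\cos q\cos y$. It vanishes at $q=\pi/2$, where its $q$-derivative is $-\cos y$. We therefore set
$$
Q=\frac\pi2+b\beta_1+b^2\beta_2+bP .
$$
The function $\beta_1(t,y)$ is the primitive in $t$, with mean zero, of $h|_{q=\pi/2}$. The function $\beta_2$ is the primitive, with $\tau$ frozen, of the oscillating part of those terms of order $b^2$ which do not involve $P$. The eikonal equation becomes
\begin{equation}\label{eq:eik}
P_t=b\,\cF(t,y,P,P_y),\qquad
\cF(t,y,P,v)=-v^2-P\cos y+U+a_1v+a_2P+O(b^{1-}),
\end{equation}
with all derivatives, on bounded sets of $(P,v)$. The functions $a_1(t,y)$ and $a_2(t,y)$ are periodic in $t$ with mean zero, and they do not depend on the parameters. The function $\cF$ is even in $(y,v)$.

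The potential $U$ has the form \eqref{eq:lens}, with a different $U_0$. The matrix $(l^{2j})$, $7\le l\le N+7$, $0\le j\le N$, is invertible. So we can take the $d_l$ to be affine functions of new parameters $c_2,\dots,c_N$ in such a way that
$$
U=\fe\cos3y+\sum_{j=2}^Nc_jy^{2j}+O(y^{2N+2}).
$$

We look for $P=\sum_{j=0}^NP_j(t)y^{2j}$. With the derivatives of $\cF$ evaluated at $(t,0,P_0,0)$, define the wavelength $\lambda$ and the relative width $J$ by
\begin{equation}\label{eq:lamJ}
\lambda'=b\cF_P\lambda,\quad\lambda(0)=\lambda_0:=b^K,\qquad\quad
J'=-b(\cF_{vy}+2\cF_{vv}P_1)J,\quad J(0)=1 .
\end{equation}

\begin{lemma}\label{lem:front}
There are parameters $c=(c_1,\dots,c_N)$, bounded uniformly in $b$, and a solution $P$ of \eqref{eq:eik} modulo $O(y^{2N+2})$ on $[0,T)$ with the following properties. The functions $P_0$, $J$ and $\lambda'/\lambda$ are smooth on $[0,T]$ and bounded with all their derivatives. Moreover
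$$
\lambda\sim\lambda_0e^{-bt},\qquad J\sim\min\big(1,b(T-t)\big),\qquad
|\del_t^iP_j|\lesssim r^{-i}J^{1-2j}\quad(j\ge1,\ i\ge0).
$$
\end{lemma}

\begin{proof}
\emph{Step I: the focus.} We solve $P_0'=b\cF(t,0,P_0,0)$ with $P_0(0)=\fe(0)/(1+\mu)$. The coefficient $P_1$ solves a Riccati equation, and we take $P_1(0)=0$. In terms of $J$ and $\tilde J=P_1J$ this is the linear system
$$
J'=-b(\cF_{vy}J+2\cF_{vv}\tilde J),\qquad
\tilde J'=b\big((\cF_P+\cF_{vy})\tilde J+\tfrac12\cF_{yy}J\big).
$$
The terms containing $a_1$ and $a_2$ are removed, up to $O(b^{2-})$, by linear substitutions of the form $\mathrm{Id}+O(b)$. Since $bT\lesssim|\log b|$, we obtain
$$
P_0=\frac{\fe}{1+\mu}+O(b^{1-}),\qquad \lambda=\lambda_0e^{-bt}\big(1+O(b^{1-})\big).
$$
In the variable $x=bt-bT+c_1$, the system for $(J,\tilde J)$ is then an $O(b^{1-})$ perturbation of
$$
J_x=4\tilde J,\qquad J_{xx}+J_x+\Big(18-\frac2{1+\mu}\Big)e^{\mu x}J=0 .
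$$
The forward propagator of this limit system is bounded on every half-line $x\le C$. It has a solution $J_\infty$ with $(J_\infty,J_\infty')\to(1,0)$ as $x\to-\infty$. By Sturm comparison $J_\infty$ has a first zero $x_0$, and this zero is simple.

We restrict to $|c_1-x_0|\le1$. The initial value of $x$ tends to $-\infty$, so $(J,4\tilde J)=(J_\infty,J_\infty')+o(1)$ uniformly. Thus $J$ has a simple first zero $T_c$, which depends continuously on $c$, and
\begin{equation}\label{eq:Tc}
c_1+b(T_c-T)=x_0+o(1),\qquad J\sim\min\big(1,b(T_c-t)\big).
\end{equation}

\emph{Step II: the aberrations.} For $j\ge2$, the coefficient of $y^{2j}$ in \eqref{eq:eik} gives
\begin{equation}\label{eq:Pj}
(\lambda^{-1}J^{2j}P_j)'=b\lambda^{-1}J^{2j}S_j .
\end{equation}
Here $S_j-c_j$ is a polynomial in $P_1,\dots,P_{j-1}$, and each of its monomials $P_{j_1}\cdots P_{j_m}$ satisfies $\sum_i(2j_i-1)\le2j$. The parameters $c_2,\dots,c_N$ enter its coefficients only through terms $O(b^{1-})$. So for small $b$ the constants in this step do not depend on the bounded set over which these parameters range.

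We define inductively
$$
\delta_j=\frac{\int_0^{T_c}\lambda^{-1}J^{2j}S_j\,dt}{\int_0^{T_c}\lambda^{-1}J^{2j}\,dt},
\qquad
P_j=b\lambda J^{-2j}\int_0^t\lambda^{-1}J^{2j}(S_j-\delta_j)\,dt' .
$$
Suppose that $|P_i|\lesssim J^{1-2i}$ for $1\le i<j$. Then $|S_j-c_j|\lesssim J^{-2j}$, and hence $|\delta_j-c_j|\lesssim1$. For $T_c-t\ge1/b$ we get $|P_j|\lesssim b\lambda\int_0^t\lambda^{-1}\lesssim1$. For $T_c-t\le1/b$ we replace $\int_0^t$ by $-\int_t^{T_c}$ and get $|P_j|\lesssim J^{1-2j}$. This closes the induction. In particular $|\delta_j-c_j|\le C_0$ for a fixed $C_0$.

\emph{Step III: the choice of parameters.} By \eqref{eq:Tc}, the continuous map
$$
c\mapsto\big(c_1+b(T_c-T),\ c_2-\delta_2,\ \dots,\ c_N-\delta_N\big)
$$
sends $[x_0-1,x_0+1]\times[-C_0,C_0]^{N-1}$ into itself. By Brouwer's theorem it has a fixed point. There $T_c=T$ and all $\delta_j$ vanish, so \eqref{eq:Pj} holds. The bounds on derivatives follow by differentiating the equations, since $b/J\lesssim1/r$.
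\end{proof}

We fix these parameters and put $\lambda_*=\lambda(T)\sim b^N$.

\subsection{The profile}
Introduce
$$
\theta=q-Q(t,y),\qquad\vartheta=\frac\theta\lambda,\qquad Y=\frac y{bJ},\qquad
\cT=\{|\vartheta|\le1,\ |Y|\le1\},
$$
and the two times
$$
T_1=T-\lambda_*/\lambda_0\ <\ T_2=T-b^{-5}\lambda_* .
$$
In this subsection we write $f=\mathcal O(\varpi)$ if $f$ and all its iterated derivatives under $r\del_t$, $\del_\vartheta$, $\del_Y$ are $O(\varpi)$ for bounded $(\vartheta,Y)$. Here $r$ is treated as a weight and is not differentiated.

By Lemma \ref{lem:front}, $P$ and $P_y$ are polynomials in $y/J=bY$ with coefficients $\mathcal O(1)$. Consequently
\begin{equation}\label{eq:Q}
Q_t-\cH(t,Q,y,Q_y)=\mathcal O(b^{2N})=\mathcal O(\lambda_*^2),\qquad
Q(t,y)-Q(t,0)=\mathcal O(b^3J).
\end{equation}
Let $\mathfrak a(t)=-\frac12+O(b)$ be the value of $g^{-1}(dt,d\theta)$ at $\vartheta=Y=0$. Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.

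\begin{proposition}\label{prop:pulse}
On $0\le t\le T_2$ there is a smooth function, supported in $\cT$, of the form
$$
\psi=b^{-5/2}\lambda_*^{3/2}\,(|\mathfrak a|J)^{-1/2}\,V,\qquad V=V_0(\vartheta)\chi(Y)+\mathcal O(b^{1/3}),
$$
such that $\|L\psi\|_{C^{k+5}}\le\lambda_*^4$. The profile $V_0\in C_c^\infty(-1,1)$ is nonzero and independent of $b$.
\end{proposition}

\begin{proof}
We compute the inverse metric in the coordinates $(t,\vartheta,Y)$, using
$$
\lambda\,d\vartheta=d\theta-\vartheta\lambda'dt,\qquad bJ\,dY=dy-y(J'/J)\,dt .
$$
Put $A=g^{-1}(dt,d\theta)=\mathfrak a+\mathcal O(b^2)$. The definition of $\cH$ and \eqref{eq:Q} give
$$
g^{-1}(d\theta,d\theta)=2A\lambda\vartheta\,\cH_q+\mathcal O(\lambda^2),\qquad
g^{-1}(d\theta,dy)=-A\cH_v+\mathcal O(\lambda),
$$
where the derivatives of $\cH$ are taken at $(t,Q,y,Q_y)$. By \eqref{eq:lamJ}, $\cH_q=\lambda'/\lambda+\mathcal O(b^2)$ and $-\cH_v=yJ'/J+\mathcal O(b^3)$. Hence
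$$
\lambda g^{t\vartheta}=\mathfrak a+\mathcal O(b^2),\qquad
\lambda g^{\vartheta\vartheta}=\mathcal O(b^2),\qquad
\lambda g^{\vartheta Y}=\mathcal O(b^2/J),
$$
while $g^{tt}$, $bJg^{tY}$ and $(bJ)^2g^{YY}$ are $\mathcal O(1)$. The volume density is a constant times $\lambda J(1+O(b^{2-}))$. Since $J\lesssim r$, the equation $L\psi=0$ takes the form
$$
\del_t\del_\vartheta V=\cR V .
$$
Here $\cR$ is an operator of second order in $r\del_t,\del_\vartheta,\del_Y$ with coefficients $\mathcal O(\varpi)$, where
$$
\varpi=\frac{b^{3/2}}J+\frac\lambda{(bJ)^2},\qquad
\int_0^{T_2}\varpi\,dt+\sup_{t\le T_2}r\varpi\le b^{1/3}.
$$

The coefficients of $\cR$ depend on $\vartheta$ polynomially and through $q=Q+\lambda\vartheta$. As $\lambda\lesssim b^K$, we may replace them by their Taylor polynomials in $\vartheta$ of a fixed high degree, with an error smaller than any prescribed power of $b$. Then we define
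$$
V^{(0)}=V_0(\vartheta)\chi(Y),\qquad
V^{(i+1)}=\int_0^t\int_{-\infty}^\vartheta\cR V^{(i)}\,d\vartheta'\,dt' ,
$$
where $V_0$ is a derivative of $\chi$ of very high order. Each step uses up a bounded number of the vanishing moments of $V_0$. So any prescribed number of iterates are supported in $\cT$, and $V^{(i)}=\mathcal O(b^{i/3})$. An ordinary derivative costs at most a factor $C\lambda_*^{-1}$ on $t\le T_2$. A sufficiently long sum $V=\sum_iV^{(i)}$ therefore has the required properties.
\end{proof}

\section{Proof of the blowup}\label{sec:proof}

In this section $\del$ stands for $\del_s,\del_q,\del_y$, and we replace $\lambda$ by the comparable weight $\lambda_0e^{-bt}$, except in the definition of $\vartheta$. For any function $f$ we write $f_I=\lambda^{|I|}\del^If$ and $\del f_I=\lambda^{|I|}\del\del^If$. On $t\le T_1$ put
$$
\varrho=r/\lambda\gtrsim\lambda_0^{-1},\qquad
\Lambda=\lambda_*^3\lambda^{-3/2}\big(1+\lambda^{1/2}/r\big),\qquad
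\mathbf L=g^{\alpha\beta}\theta_\alpha\del_\beta .
$$
The function $\Lambda$ will bound the error. It satisfies
\begin{equation}\label{eq:Lam}
\Lambda\lesssim\lambda^{3/2}+\lambda\varrho^{-1}\lesssim\lambda\varrho^{-1/2},\qquad
e^{\frac32b(t-t')}\Lambda(t')\lesssim\Lambda(t)\quad(t'\le t).
\end{equation}
On the interval $\cI_t=[t-r(t),t]$ the quantities $r$, $\lambda$, $\Lambda$ vary by bounded factors. The interval $[0,t]$ is covered by at most $b^{-2}$ intervals $\cI_{t'}$ with $t'\le t$.

The sections of $\cT$ have area $O(\lambda r)$, and $g^{-1}(d\theta,d\theta)=O(\lambda)$ for bounded $(\vartheta,Y)$. By Proposition \ref{prop:pulse}, for $|I|\le5$,
\begin{equation}\label{eq:psi}
|\psi_I|\le\lambda\alpha,\qquad d\psi_I=O(\alpha)\,d\theta+O(\alpha/\varrho),
\qquad\alpha:=B(\lambda_*/\lambda)^{3/2}\varrho^{-1/2}.
\end{equation}
This gives the null form estimates
\begin{equation}\label{eq:null}
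|g^{-1}(d\psi_I,d\psi_{I'})|\lesssim\alpha^2/\varrho,\qquad
|g^{-1}(d\psi_I,dv)|\lesssim\alpha\big(|\mathbf Lv|+\varrho^{-1}|\del v|\big).
\end{equation}
By \eqref{eq:N}, $|\cN(\psi)_I|\lesssim\alpha^2+\alpha^3/(\lambda\varrho)$ for $|I|\le3$. Since $H_0$ and $L\psi$ are $O(\lambda_*^4)$, we conclude that
\begin{equation}\label{eq:source}
\sum_{|I|\le3}\int_{\cI_t\cap[0,T_1]}\|\cP(\psi)_I\|_{L^2}\,dt'\le B\Lambda(t).
\end{equation}

\paragraph{Bootstrap assumptions and direct consequences.}
Let $\chi_0(t)$ be smooth, zero for $t\le\frac12$ and one for $t\ge1$. We solve
\begin{equation}\label{eq:w}
Lw+\cN(\psi+w)-\cN(\psi)=-\chi_0\cP(\psi),\qquad w=0\ \text{ for }t\le0 .
\end{equation}
Then $\phi=\psi+w$ satisfies $\cP(\phi)=0$ for $t\ge1$. Let $\gamma$ be given by \eqref{eq:N} for this $\phi$, and put
$$
R_I=\big(\cN(\psi+w)-\cN(\psi)\big)_I-\gamma^{\alpha\beta}\del_\alpha\del_\beta w_I .
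$$
We measure $w$ by
$$
\cY=\|w\|_{L^2}+\sum_{|I|\le3}\|\del w_I\|_{L^2},\qquad
\cG=\sum_{|I|\le3}\|1_\cT\,\mathbf Lw_I\|_{L^2},\qquad
W=\lambda^{-1}\sum_{|I|\le2}\sup_{[t-\lambda,t]}\|w_I\|_{L^\infty},
$$
and the nonlinear errors by
$$
\cE=\|\cN(\psi+w)-\cN(\psi)\|_{L^2}
+\sum_{|I|\le3}\Big(\|R_I\|_{L^2}+\sum_{\mu,\alpha}\|\del_\mu\gamma^{\alpha\beta}\,\del_\beta w_I\|_{L^2}\Big).
$$
We assume, for all $t$ in an interval $[0,t^*]\subset[0,T_1]$, that
\begin{equation}\label{eq:BA}
|w|+|\del w|\le b^2,\qquad\int_{\cI_t}\cE\,dt'\le\Lambda(t).
\end{equation}
For large $K$, the first assumption and \eqref{eq:psi} give $|\gamma|\le b$.

\begin{lemma}\label{lem:cons}
Under the assumptions \eqref{eq:BA}, for $t\le t^*$,
\begin{align}
\cY+\lambda W&\le B\Lambda,\qquad |\gamma|\le B/\varrho,\label{eq:c1}\\
\int_{\cI_t}\cG^2\,dt'&\le B\lambda\Lambda^2,\label{eq:c2}\\
\int_{\cI_t}\lambda W\,dt'&\le B\lambda_0^{1/65}r^{1/2}\Lambda .\label{eq:c3}
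\end{align}
\end{lemma}

\begin{proof}
\emph{Energy.} By \eqref{eq:source} and \eqref{eq:BA}, $\|Lw\|_{L^1(\cI_t;L^2)}\le B\Lambda$. Proposition \ref{prop:lin}, Duhamel's formula and \eqref{eq:Lam} give $\|w\|_1\le B\Lambda$.

Now let $1\le|I|\le3$, and let $i=i(I)$ be the number of factors $\del_q$ in $\del^I$. By \eqref{eq:L}, $\del^Iw$ satisfies the equation of Lemma \ref{lem:energy} with this $i$. Apart from $R_I$ and the derivatives of $\chi_0\cP(\psi)$, its right side contains three kinds of terms:
\begin{itemize}
\item $O(b)\,\del\del^{I'}w$ with $|I'|=|I|$ and $i(I')=i+1$, which arise when $\del_s$ or $\del_y$ falls on $h$;
\item $O(b^{2-})\,\del\del^{I'}w$ with $|I'|=|I|$;
\item $O(b)\,\del^{I'}w$ with $|I'|\le|I|$.
\end{itemize}
Put $\mathbf E=\sum_{1\le|I|\le3}\epsilon_2^{|I|-i}\lambda^{2|I|}E_i[\del^Iw]$ with a small constant $\epsilon_2$. Terms of the first kind contribute at most $C\epsilon_2^{1/2}b\mathbf E$ to $\mathbf E'$. Those of the second kind contribute $o(b)\mathbf E$. Those of the third kind gain a factor $\lambda$. The main terms, together with the derivative of the weight, give the rate
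$$
\big(1.28(1+2|I|)-2|I|\big)b\le2.96\,b .
$$
For small $\epsilon_2$ we obtain
$$
\frac{d}{dt}\mathbf E^{1/2}\le\frac32b\,\mathbf E^{1/2}
+C\Big(\cE+\|w\|_1+\sum_{|I|\le3}\|\cP(\psi)_I\|_{L^2}\Big).
$$
By \eqref{eq:Lam}, $\cY\le B\Lambda$. Sobolev's inequality at scale $\lambda$ and the bound $\|w\|_{L^\infty}\lesssim|\log\lambda|\,\|w\|_{H^1}+\lambda\|w\|_{H^2}$ give $\lambda W\le B\Lambda$. In particular $W\le B\varrho^{-1/2}$, and so $|\gamma|\lesssim|\phi|+|\del\phi|^2\le B/\varrho$.

\emph{Ghost weight.} Let $G$ be smooth, bounded and nondecreasing, with $G'=1$ on $[-1,1]$ and $G'=0$ outside $[-2,2]$. Let $\cJ$ be the current \eqref{eq:current} of $\lambda(t)^{|I|}\del^Iw$, where $|I|\le3$. We have just seen that $\del_\alpha\cJ^\alpha$ has $L^1$ norm at most $B\Lambda^2$ over $\cI_t$. Integrate the divergence of $\chi(Y/2)\chi(\theta)G(\vartheta)\cJ$ over $\cI_t$. The derivatives of the two cutoffs are at most $B/r$, so
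$$
\iint\chi(Y/2)\,G'(\vartheta)\,\cJ^\alpha\del_\alpha\vartheta\le B\Lambda^2 .
$$
On the support of the integrand, $\lambda\,d\vartheta$ and $d\theta$ are within $O(\lambda)$ of a null covector close to $dq$. The multiplier $Z$ is uniformly timelike. By the positivity of the energy flux through a null surface,
$$
\lambda\,\cJ^\alpha\del_\alpha\vartheta\ge C^{-1}|\mathbf Lw_I|^2-B\varrho^{-1}|\del w_I|^2 .
$$
Since $r/\varrho=\lambda$, this proves \eqref{eq:c2}.

\emph{Dispersion.} We claim that $\|Lw\|_{L^1(\cI_t;L^1)}\le B\lambda^{1/2}\Lambda$. Inside $\cT$ this follows from the Cauchy--Schwarz inequality. Outside $\cT$ we have $Lw=-\cN(w)-\chi_0H_0$, and $\|\cN(w)\|_{L^1}\lesssim\lambda^{-1}\cY^2\le B\varrho^{-1/2}\Lambda$. This proves the claim.

Interpolating with the $L^2$ bound gives $\|Lw\|_{L^1(\cI_t;L^{5/3})}\le B\lambda_0^{1/10}\Lambda$. Since $L^{5/3}\subset H^{-1/5}$, Proposition \ref{prop:lin} and \eqref{eq:strich} with $\delta=4/5$ yield
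$$
\|w\|_{L^4([t-2,t];L^\infty)}\le B\lambda_0^{1/10}\Lambda(t).
$$
On a spacetime cube of side $\lambda$, rescaled to unit size, we have $\|w\|_{C^2}\lesssim\|w\|_{L^4}^{2/13}\|w\|_{H^4}^{11/13}$. The last norm is at most $B\Lambda$ by \eqref{eq:c1}. Hence
$$
\lambda W(t)\le B\Lambda^{11/13}\Big(\lambda^{-1}\int_{t-\lambda}^t\|w\|_{L^\infty}^4\,dt'\Big)^{1/26}.
$$
H\"older's inequality now gives \eqref{eq:c3}, even with $r^{25/26}$ in place of $r^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:improve}
If $K$ is a large enough absolute constant, the solution of \eqref{eq:w} exists and is smooth on $[0,T_1]$, and \eqref{eq:c1} holds there.
\end{proposition}

\begin{proof}
We improve \eqref{eq:BA}. The first assumption is improved by $W\le B\lambda_0^{1/2}$.

For the second, expand the terms in $\cE$ by \eqref{eq:N} and the Leibniz rule. Each is a bounded function times a product of derivatives of $\psi$ and $w$. At least one factor involves $w$, and at most four derivatives fall on any $w$. The factors $\lambda^{-1}\psi_I$, and the factors $\lambda^{-1}w_I$ with $|I|\le2$, are at most $B\varrho^{-1/2}\le1$.

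We put the most differentiated $w$ in $L^2$ and the other factors in $L^\infty$. This fails only for a product of two third derivatives of $w$. For that product we use the Gagliardo--Nirenberg inequality on spacetime strips of duration $\lambda$:
$$
\|\lambda^2\del^3w\|_{L^4}^2\lesssim W\sum_{|I|\le3}\|\del w_I\|_{L^2}.
$$
After integration in time it gives the same bound. There are three types of terms.

\emph{(a) Terms coming from $\phi\,a^{\alpha\beta}$ and $F_2$.} If some $w$ is differentiated, or if there is no factor $\psi$, they are bounded in $L^2$ by $B\varrho^{-1/2}\cY$. The others, such as $w\,\del^2\psi$, are supported in $\cT$ and are bounded in $L^2$ by $C\alpha W(\lambda r)^{1/2}\le B\lambda W$. By \eqref{eq:c1} and \eqref{eq:c3}, the integral over $\cI_t$ is at most $B\lambda_0^{1/65}\Lambda$.

\emph{(b) Terms coming from the second part of $\gamma$, with one factor $w$.} If a derivative falls on $g$, we gain a factor $\lambda$ and argue as in (a). Otherwise the term contains a contraction $g^{-1}(d\psi_I,dw_{I'})$ with $|I'|\le3$. By \eqref{eq:null} its norm is at most $B\lambda^{-1}\varrho^{-1}(\cG+\varrho^{-1}\cY)$. By \eqref{eq:c2}, its integral is at most $B\varrho^{-1/2}\Lambda$.

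\emph{(c) Terms coming from the second part of $\gamma$, with several factors $w$.} Their integral is at most $B\Lambda\cdot\lambda^{-1}\varrho^{-1/2}\int_{\cI_t}W$. If $r\le\lambda^{1/2}$, then $W\le B/\varrho$, and we get $B\varrho^{-1/2}\Lambda$. If $r\ge\lambda^{1/2}$, then $\Lambda\lesssim\lambda^{3/2}$, and \eqref{eq:c3} gives $B\lambda_0^{1/65}\Lambda$.

Altogether $\int_{\cI_t}\cE\le B\,b^{K/65}\Lambda\le\Lambda/2$ for large $K$. The bound on $\cY$ controls $w$ in $H^4\times H^3$. So the standard local theory and a continuity argument give $t^*=T_1$.
\end{proof}

\paragraph{The approach to the focus.}
Let $x_*$ be the point $t=T$, $q=Q(T,0)$, $y=0$, and put $r_1=T-T_1=\lambda_*/\lambda_0$. Choose affine coordinates $(s',q',y')$ centered at $x_*$ in which $g(x_*)=-4ds'dq'+dy'^2$ and
$$
q'=q-Q(T,0)-Q_t(T,0)(t-T),\qquad s'=(1+O(b))(t-T)+O(1)q',\qquad y'=(1+O(b))y .
$$
This is possible because $dq'$ is null at $x_*$ and $g$ is invariant under $y\mapsto-y$. We boost and rescale:
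$$
\hat s=\frac{b^4s'}{\lambda_*},\qquad\hat q=\frac{q'}{\lambda_*},\qquad\hat y=\frac{b^2y'}{\lambda_*},
\qquad\hat\phi=\frac{b^2\phi}{\lambda_*},\qquad\hat r=\frac{b^4(T-t)}{\lambda_*}.
$$
We work in the ball of radius $b^{-5}r_1$ about $x_*$, measured in the original coordinates. Recall that $N\ge10K$. By \eqref{eq:P}, as long as $\hat\del\hat\phi$ is small, $b^{-2}\lambda_*\cP(\phi)$ equals
\begin{equation}\label{eq:flat}
\Big(m^{\alpha\beta}-\frac{\hat\del^\alpha\hat\phi\,\hat\del^\beta\hat\phi}{1+\hat\del^\mu\hat\phi\,\hat\del_\mu\hat\phi}+e^{\alpha\beta}\Big)\hat\del_\alpha\hat\del_\beta\hat\phi+e .
\end{equation}
Here $m=-4d\hat s\,d\hat q+d\hat y^2$ is used to raise indices. The functions $e^{\alpha\beta}$ and $e$ of $(\hat x,\hat\phi,\hat\del\hat\phi)$ are $O(\lambda_*^{1/2})$, together with their derivatives.

On $\cT\cap\{T_1\le t\le T_2\}$ we have $b^{-1}\le\hat r\le\lambda_0^{-1}$ and $b^3J\sim\lambda_*\hat r$. So \eqref{eq:Q} gives
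$$
|\hat q|+|\hat y|\lesssim\hat r,\qquad |\hat\del^I\vartheta|\lesssim\hat r^{1-|I|},\qquad|\hat\del^IY|\lesssim\hat r^{-|I|}.
$$
Also $m^{-1}(d\vartheta,d\vartheta)=O(\lambda_*^{1/2})$. By Proposition \ref{prop:pulse},
\begin{equation}\label{eq:hatpsi}
|\hat\del^I\hat\psi|\lesssim b\,\hat r^{-1/2},\qquad
\big|m^{-1}(d\hat\del^I\hat\psi,d\hat\del^{I'}\hat\psi)\big|\lesssim b^2\hat r^{-2}.
\end{equation}
Thus the pulse is small in the boosted frame.

We use the time function $\hat t=\hat s+\epsilon_3\hat q$ with a small constant $\epsilon_3>0$. On the tube, $\hat r/2\le-\hat t\le2\hat r$ and $(\del_{\hat q}-\epsilon_3\del_{\hat s})\vartheta\sim1$. So its sections by the level sets of $\hat t$ have area $O(|\hat t|)$. The end $t=T_2$ of the tube lies outside the wedge
$$
\mathcal W=\{t\ge T_1,\ \hat t\le-3/b\},
$$
so $\psi$, extended by zero, is smooth on $\mathcal W$. Finally let
$$
\mathcal K=\big\{|(q-Q(T,0),y)|<C_1(T-t)\big\},
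$$
where the constant $C_1$ is at least twice the propagation speed of $g$.

\begin{proposition}\label{prop:focus}
The solution $\phi$ extends to a smooth solution $\psi+w$ of $\cP(\phi)=0$ on $\mathcal W\cap\mathcal K$. There $\sigma=o(1)$ and $|\del w|\lesssim b^2$.
\end{proposition}

\begin{proof}
Let $\chi_1$ be a spacetime cutoff at scale $r_1$ about $x_*$, equal to one near $\mathcal K\cap\{t\ge T_1\}$. In $\mathcal W$ we solve
$$
\cP(\psi+w')=(1-\chi_1)H_0 ,
$$
where $w'$ has the Cauchy data of $\chi_1w$ on $t=T_1$. By finite speed of propagation, $w'$ continues $w$ in $\mathcal K$ and vanishes outside the causal future of the support of $\chi_1$. In that future $q'\gtrsim-r_1$. So in $\mathcal W$ the support of $w'$ stays within $O(b^{-4}r_1)$ of $x_*$, where the boosted coordinates are at most $B/\lambda_0$.

Let $\hat E(\hat t)=\sum_{|I|\le3}\|\hat\del\hat\del^I\hat w'\|_{L^2}$, with norms taken on the slices of $\mathcal W$. These are half-planes, so Sobolev's inequalities hold on them with uniform constants. We apply the standard energy estimate to \eqref{eq:flat}, and list the contributions.
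\begin{itemize}
\item On $t=T_1$ we have $\cY+\lambda W\le B\lambda_*\lambda_0$ by \eqref{eq:c1}. The same bound holds for $w'$, whose higher time derivatives are given by the equation. After rescaling, this boundary contributes at most $B\lambda_0$ to $\hat E$.
\item By \eqref{eq:hatpsi} and the bounds for $L\psi$ and $H_0$, the source and its first three derivatives have norm $O(b^3|\hat t|^{-2}+\lambda_*^{1/3})$.
\item The undifferentiated $\hat w'$ enters only through $e^{\alpha\beta}$ and $e$. By Poincar\'e's inequality its norm is at most $B\hat E/\lambda_0$.
\end{itemize}
As long as $\hat E$ is small, we therefore have
$$
\hat E(\hat t)\lesssim B\lambda_0+\frac{b^3}{|\hat t|}
+\int_{-B/\lambda_0}^{\hat t}\Big(\frac{b^2}{|\hat t'|}+\frac{b\hat E}{|\hat t'|^{1/2}}+\hat E^2+\lambda_*^{1/3}\Big)\hat E\,d\hat t' .
$$
Assume that $\hat E\le b^2/|\hat t|+\lambda_0^{3/4}$. For large $K$, the bracket then has integral $o(1)$. Gronwall's inequality gives $\hat E\lesssim b^3/|\hat t|+B\lambda_0$, which improves the assumption.

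Both faces of the wedge are spacelike, so the local theory continues the solution to all of $\mathcal W$. There $|\hat\del\hat w'|\lesssim b^4$, which means $|\del w'|\lesssim b^2$. Finally $|\sigma|\lesssim|\hat\del\hat\phi|^2=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal D$ be the interior of $\{1\le t\le T_1\}\cup(\mathcal W\cap\mathcal K)$. On $\mathcal D$ the map $X+\phi\nn$ is a smooth periodic timelike minimal immersion.

\emph{The data.} On $t\le T_1$ this immersion is within $o(1)$ of the plane wave in $C^1$. So it is the graph of a periodic solution $u$ of \eqref{eq:main} with $|\del u|\le4/p$. On $t\le10$ we have $\|\psi\|_{C^{k+5}}\le B\lambda_*^{3/2}\lambda_0^{-k-5}=o(1)$. The usual energy estimates for \eqref{eq:w} on this bounded interval then give $\|w\|_{C^{k+1}}=o(1)$. By \eqref{eq:x0}, the slice $x^0=2$ lies in $3<t<5$. As $b\to0$, the data of $u$ on this slice converge in $H^{k+1}\times H^k$ to those of $\frac2p\cos(x^0+x^1)$. For large $p$ and small $b$ their norm is at most $\eps$. We take $x^0=2$ as the initial time, which is only a translation.

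\emph{A vertical tangent.} Consider the segment $\hat r=7/b$, $y=0$, $|\vartheta|\le1$. It lies in $\mathcal D$. By Propositions \ref{prop:pulse} and \ref{prop:focus}, on this segment
$$
d\phi=M\big(V_0'(\vartheta)\,dq+o(1)\big),\qquad M\sim b^{-1/2}.
$$
Since $g^{sq}=-\frac12+o(1)$, formula \eqref{eq:normal} gives $\mathbf N=\frac M2\big(V_0'(\vartheta)X_s+o(1)\big)$. By the choice of $T$ we have $\sin s=1+o(1)$ there. So \eqref{eq:coord} gives, on the background,
\begin{equation}\label{eq:Xs}
\del_sx^3=-\frac2p+o(1),\qquad\del_s(x^0+x^3)=\frac12\Big(1-\frac2p\Big)^2+o(1).
\end{equation}
The function $V_0'$ takes both signs. Hence the $x^3$-component of $\mathbf N$ vanishes at some point $x_\sharp$ of the segment. At this point the vertical direction is tangent to the hypersurface.

\emph{Finite lifespan.} Causal vectors of the induced metric $g_\phi+d\phi^2$ are causal for $g_\phi=g+o(1)$, and $\hat t$ is a time function in $\mathcal W$. So the part of the causal past of $x_\sharp$ with $x^0\ge2$ is a compact subset of $\mathcal D$. On it, $x^0\le x^0(x_\sharp)$.

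Suppose that $u$ extends smoothly beyond the time $x^0(x_\sharp)$. We claim that near every point of this compact set the immersion takes its values in the graph of $u$. This holds near the initial time. If the claim fails, take a point where it fails with least $t$. By continuity the two hypersurfaces are tangent at this point, so near it they are graphs over the same plane and solve the same hyperbolic equation. They agree near a cross-section of the solid past light cone of the point. By local uniqueness they agree near the point itself, which proves the claim. At $x_\sharp$ the claim is absurd, since a smooth graph has no vertical tangent. Thus $T_*\le x^0(x_\sharp)<\infty$.

\emph{The cascade.} Put $x^0_*=\nu T/(2p^2)$. By \eqref{eq:x0}, for large $p$ we have $T_*\le x^0_*+\frac1{10}$. The slab $x^0_*-1\le x^0\le x^0_*-\frac14$ lies in $\{t<T_1\}$ and contains $\{T-\frac32\le t\le T-1\}$. On the latter set $J\sim b$, so
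$$
\|\del^2\psi\|_{L^2}\sim b^{-3}\lambda_*^{-1/2}(\lambda_*b^2)^{1/2}=b^{-2},\qquad
\|\del^2w\|_{L^2}\le B\lambda_*^{1/2}.
$$
The second fundamental form of the solution is $(1+o(1))\del^2\phi+O(1)$. It is comparable to $\del^2u$ and, by \eqref{eq:main}, to the spatial gradient of $\del u$. Hence $\|\del u(T')\|_{H^1}\gtrsim b^{-2}$ at some time $T'$ in the slab. This proves \eqref{eq:cascade}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the correspondence of Bordemann and Hoppe \cite{BH}. Put $x^+=x^0+x^3$ and $x^-=(x^0-x^3)/2$. A timelike graph $x^-=\Theta(x^+,x^1,x^2)$ has area density $1/\rho:=(2\del_+\Theta+|\nabla\Theta|^2)^{1/2}$. It is minimal if and only if $\del_+\rho+\operatorname{div}(\rho\nabla\Theta)=0$. The definition of $\rho$ is Bernoulli's law for the Chaplygin gas. So such graphs correspond exactly to smooth potential flows with time $x^+$ and velocity $v=\nabla\Theta$. The plane $x^3=0$ corresponds to $(\rho,v)=(1,0)$.

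For large $p$ and small $b$, our hypersurface gives irrotational data of size at most $\eps$ at $x^+=2$. A global smooth flow with these data would give a minimal graph over $\{x^+\ge2\}$. By the uniqueness argument above, this graph would contain the immersion near the segment $\hat r=7/b$, $y=0$, $|\vartheta|\le1$. By the second formula in \eqref{eq:Xs}, the direction $\del_-$ is tangent to the immersion at some point of that segment. This is a contradiction.
\end{proof}

\end{document}
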